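# Inhomogeneous Einstein metrics on spheres and projective spaces in all high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct inhomogeneous Einstein metrics on $S^N$ for every $N\ge10$, on $\mathbb{CP}^N$ for every $N\ge5$, and on $\mathbb{HP}^N$ for every $N\ge3$. On the projective spaces their number grows linearly with $N$. Together with earlier work, this shows that every sphere of dimension at least five has a non-round Einstein metric. It also answers Berger's question on $\mathbb{CP}^N$ for all $N\geq 3$. The proof is a degree argument and uses no computer assistance.

## 1. Introduction

Does a compact rank one symmetric space carry an Einstein metric other than its standard one? Ziller [Zi] classified the homogeneous examples. They are Jensen's metric on $S^{4l+3}$, the Bourguignon–Karcher metric on $S^{15}$, and Ziller's metric on $\mathbb{CP}^{2l+1}$. To my knowledge, the best previous inhomogeneous results are the following.

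* **Spheres.** Böhm [Bö] found infinitely many inhomogeneous Einstein metrics on $S^5,\dots,S^9$. Sasakian geometry gives examples in all odd dimensions $\ge5$ [BGK, GK, LST]. In even dimensions, examples were known only on $S^6$ [Bö, FH], $S^8$ [Bö, Ch], $S^{10}$ [NW] and, with computer assistance, $S^{12}$ [BH, Wa].
* **Complex projective spaces.** Berger asked in 1965 whether $\mathbb{CP}^N$ has a second Einstein metric (see [CR]). Cao-Labora and Rodríguez-Vázquez [CR] gave a computer-assisted construction of inhomogeneous ones for $3\le N\le7$. The question remained open for $N=2$ and for all even $N\ge8$.
* **Quaternionic projective spaces.** No non-standard Einstein metric was known.

**Theorem.** *Each of the following manifolds $M$ carries an inhomogeneous Einstein metric of positive scalar curvature, invariant under the linear action of the group $\Gamma$.*

* $(\mathbb S)$ $\;M=S^N$ *with $N\ge10$, and* $\Gamma=\mathrm{Sp}(2)\mathrm{Sp}(1)\times\mathrm{SO}(N-7)$.
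* $(\mathbb H)$ $\;M=\mathbb{HP}^{p+q+1}$ *with $p,q\ge1$, and* $\Gamma=\mathrm{Sp}(p+1)\times\mathrm{Sp}(q+1)$.
* $(\mathbb C)$ $\;M=\mathbb{CP}^{2p+q+2}$ *with $p,q\ge1$, and* $\Gamma=\mathrm{Sp}(p+1)\times\mathrm{U}(q+1)$.

*This gives at least $\lfloor (N-1)/2\rfloor$ pairwise non-homothetic inhomogeneous Einstein metrics on $\mathbb{HP}^N$, and at least $\lfloor (N+1)/4\rfloor$ on $\mathbb{CP}^N$ for $N\ge5$.*

Combining this with [Bö] and [CR] gives the following.

**Corollary.** *Every simply connected compact rank one symmetric space of dimension greater than four admits an inhomogeneous Einstein metric, with the possible exceptions of $\mathbb{HP}^2$ and the Cayley plane.*

**Method.** As in [Bö, FH, CR], we shoot from both singular orbits and match at the orbit of maximal volume. For the actions above, the ratios of the metric coefficients satisfy a cooperative system, so solutions with monotone ratios can be counted separately from all others. This idea comes from the theory of travelling waves [VVV]. We deform the equations to a system with no monotone solution. The standard metric is a nondegenerate monotone solution, so by parity there is another one.

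The main work is compactness along the deformation. As in [Bö], it depends on the linearization at singular solutions. The choice of $S^7$ in case $(\mathbb S)$ is suggested by Chi's metric on $S^8$ [Ch].

## 2. The equations

### The ansatz

In each case $\Gamma$ acts with cohomogeneity one. Projective spaces carry the quotient metrics of unit spheres. We define invariant semidefinite forms $b_i$, of ranks $d_i$, on the principal orbit.

* $(\mathbb S)$ Put $m=4$ and $k=N-8\ge2$. The orbit is $S^7\times S^k$. The forms $b_x,b_y$ are the vertical and horizontal parts of the unit metric for $S^7\to\mathbb{HP}^1$, and $b_z$ is the unit metric of $S^k$.
* $(\mathbb H)$ Put $m=4p$ and $k=4q$. The orbit $(S^{4p+3}\times S^{4q+3})/\mathrm{Sp}(1)$ is an $S^3$-bundle over $\mathbb{HP}^p\times\mathbb{HP}^q$, with its natural connection. The form $b_x$ is the unit metric on the fibres, and $b_y,b_z$ are pulled back from the two factors.
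* $(\mathbb C)$ Put $m=4p$ and $k=2q$. The orbit $(S^{4p+3}\times S^{2q+1})/\mathrm U(1)$ is a circle bundle over $\mathbb{CP}^{2p+1}\times\mathbb{CP}^q$. The form $b_a$ is the square of the connection form. The forms $b_x,b_y$ are the vertical and horizontal parts of the Fubini–Study metric for $\mathbb{CP}^{2p+1}\to\mathbb{HP}^p$, and $b_z$ is pulled back from $\mathbb{CP}^q$.

We consider metrics
$$g=dt^2+\sum g_i(t)\,b_i,\qquad 0<t<T. \tag{1}$$
In cases $(\mathbb S)$ and $(\mathbb H)$ there are $\nu=3$ coefficients $(g_i)=(x,y,z)$, of ranks $(3,m,k)$, and we use $a$ as a synonym for $x$. In case $(\mathbb C)$ there are $\nu=4$ coefficients $(a,x,y,z)$, of ranks $(1,2,m,k)$. Put $n=\sum d_i=\dim M-1$. The *ratios* are
$$r=x/y,\qquad s=a/z,\qquad \alpha=a/x,$$
so $\alpha\equiv1$ except in case $(\mathbb C)$.

Up to scale, the standard metric has $T=\pi/2$, $y=\sin^2t$ and $z=\cos^2t$. It has $x=\sin^2t$ in cases $(\mathbb S),(\mathbb C)$, and $a=\sin^2t\cos^2t$ in cases $(\mathbb H),(\mathbb C)$.

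By O'Neill's formulas [Be, Ch. 9], the Ricci eigenvalues $R_i$ of the orbits are as follows, with $c=m+8$ and $\varepsilon=0$:
$$
\begin{aligned}
(\mathbb S)\quad& xR_x=2+4r^2+k\varepsilon\sqrt s,\quad xR_y=cr-6r^2,\quad xR_z=(k-1)s+3\varepsilon\sqrt s;\\
(\mathbb H)\quad& xR_x=2+mr^2+ks^2,\quad xR_y=cr-6r^2,\quad xR_z=(k+8)s-6s^2;\\
(\mathbb C)\quad& aR_a=\alpha^2(2+mr^2)+ks^2,\quad xR_x=4-2\alpha+mr^2,\\
& xR_y=cr-(4+2\alpha)r^2,\quad aR_z=(k+2)s-2s^2.
\end{aligned}\tag{2}
$$

### The deformation

For $\theta\in[0,1]$ we *define* $R_i$ by (2), with
$$c=(1-\theta)(m+8)+\theta\sqrt{8(m+6)},\qquad \varepsilon=\theta/2 .$$
Note that $6<c\le m+8$. The function $S=\sum d_iR_i$ is homogeneous of degree $-1$ in the $g_i$. Direct differentiation shows that, for every $\theta$,
$$g_i\,\partial S/\partial g_i=-d_iR_i. \tag{3}$$

Put $L_i=g_i'/(2g_i)$, $H=\sum d_iL_i$ and $|L|^2=\sum d_iL_i^2$. Let $V$ be a positive constant multiple of $\prod g_i^{d_i/2}$, so that $V'=HV$. We study the system
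$$L_i'+HL_i=R_i-1, \tag{4}$$
$$H^2-|L|^2=S-(n-1). \tag{5}$$
For $\theta=0$ this is the equation $\mathrm{Ric}(g)=g$; see [EW].

By (3), the quantity $V^2(H^2-|L|^2-S+n-1)$ is constant along any solution of (4). Solutions of (4) and (5) satisfy
$$(VL_i)'=V(R_i-1),\qquad V''=(S-n)V,\qquad H'=-1-|L|^2\le-1-H^2/n. \tag{6}$$

### Equations for the ratios

For a ratio $v$ put $P_v=Vv'/(2v)$. Then
$$P_r'=VF/x,\qquad P_s'=VG/a,\qquad P_\alpha'=VK/a, \tag{7}$$
where $F=f(r)+\Phi$, $\;f(r)=2-cr+(m+6)r^2$, and:

| | $\Phi$ | $G$ | $K$ |
|---|---|---|---|
| $(\mathbb S)$ | $k\varepsilon\sqrt s$ | $2+4r^2+(k-3)\varepsilon\sqrt s-(k-1)s$ | $0$ |
| $(\mathbb H)$ | $ks^2$ | $mr^2+(1-s)(2-(k+6)s)$ | $0$ |
| $(\mathbb C)$ | $2(1-\alpha)(1-r^2)$ | $\alpha^2(2+mr^2)-(k+2)s(1-s)$ | $ks^2-(4+mr^2)\alpha(1-\alpha)$ |

The roots of $f$ satisfy $0<r_-\le r_+\le1$ and $r_-<1$. We have $r_+=1$ exactly when $\theta=0$, and $r_-=r_+$ exactly when $\theta=1$.

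For $r,\alpha\le1$, the partial derivatives satisfy
$$F_s\ge0,\quad F_\alpha\le0,\qquad G_r\ge0,\quad G_\alpha\ge0,\qquad K_s\ge0,\quad K_r\le0. \tag{8}$$
This is the cooperative structure.

## 3. Regular ends and the matching map

In this section $\theta<1$. Near either end of $(0,T)$, let $\rho$ be the distance to that end. The table lists the set $I$ of collapsing coefficients and the variables we use there.

| End | $I$ | $\xi$ | $Y$ | Ratios within $I$, with their end values |
|---|---|---|---|---|
| left, all cases | all but $z$ | $\sqrt x$ | $\sqrt{x/z}$ | $r=r_+$, and $\alpha=1$ in case $(\mathbb C)$ |
| right, $(\mathbb S)$ | $z$ | $\sqrt z$ | $(1,r)\sqrt{z/x}$ | none |
| right, $(\mathbb H)$ | $x,z$ | $\sqrt z$ | $\sqrt{z/y}$ | $s=1$ |
| right, $(\mathbb C)$ | $a,z$ | $\sqrt z$ | $(1,r)\sqrt{z/x}$ | $s=1$ |

Let $\delta=\sum_{i\in I}d_i\ge2$, and let $w$ be the vector of half-logarithms of the ratios within $I$. A dot denotes $d/d\tau=\xi\,d/d\rho$. Put
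$$X_i=\dot g_i/(2g_i),\qquad X_0=\dot\xi/\xi,\qquad h=\sum d_iX_i.$$
Thus $X_0$ is $X_x$ at the left end and $X_z$ at the right end. Equation (4) becomes
$$\dot X_i=(X_0-h)X_i+\xi^2R_i-\xi^2. \tag{9}$$

By (2), each $\xi^2R_i$ is a smooth function of $(w,Y)$, including at $Y=0$. Hence we obtain a smooth autonomous system in the $2\nu$ variables $(\xi,Y,w,X)$.

At $Y=0$ and the listed end values, $\xi^2R_i$ vanishes for $i\notin I$. For $i\in I$ it has a common value, which we write as $(\delta-1)\sigma^2$ with $\sigma>0$. This value is $2+mr_+^2$ at the left end and $\delta-1$ at the right end. We therefore have an equilibrium with
$$\xi=0,\qquad Y=0,\qquad X_i=\sigma\ \ (i\in I),\qquad X_i=0\ \ (i\notin I).$$

**Lemma 1.** *This equilibrium is hyperbolic, and its unstable manifold has dimension $\nu$. For $\theta=0$ we have $\sigma=1$, and the positive eigenvalues are $1$ (for $\xi,Y$) and $2$ (for $w$).*

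*Proof.* The linearization is block triangular. The variables $\xi,Y$ give the eigenvalue $\sigma$. The $X_i$ with $i\notin I$ give $-(\delta-1)\sigma$, and $X_0$ gives $-2(\delta-1)\sigma$. The remaining block is
$$\ddot w+(\delta-1)\sigma\dot w=Dw.$$
At the left end $D$ is triangular, with diagonal entries $2r_+f'(r_+)$ and, in case $(\mathbb C)$, $2(4+mr_+^2)$. At the right end $D=2(\delta+1)$ whenever $w$ is present. These entries are positive, so each contributes one eigenvalue of each sign. For $\theta=0$ they all equal $2(\delta+1)$, which gives the positive eigenvalue $2$. ∎

Call an end of a solution of (4) *regular* if it lies on this unstable manifold. A *regular solution* is one with two regular ends.

Convergence to the equilibrium is exponential in $\tau$. So at a regular end we have $\xi\sim\sigma\rho$, $|L|=O(1/\rho)$ and $V\sim\mathrm{const}\cdot\rho^\delta$, and the $g_i$ with $i\notin I$ have positive limits. Since $\delta\ge2$, the constraint (5) holds automatically, and
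$$VL_i\to0\quad\text{at a regular end}. \tag{10}$$

**Lemma 2.** *A regular solution with $\theta=0$ defines a smooth Einstein metric on $M$.*

*Proof.* Let $Z$ be the deviation of $(w,X)$ from equilibrium. For $\theta=0$,
$$\dot Z=\mathcal AZ+O(|Z|^2+\xi^2+|Y|^2),$$
where every eigenvalue of $\mathcal A$ is negative or equal to $2$. Also $\xi$, $|Y|$ and $\rho$ are comparable to $e^\tau$. Hence $Z$ and $\dot Z$ are $O(\rho^{2-\eta})$ for every $\eta>0$. It follows that
$$g_i=\rho^2\big(1+O(\rho^{2-\eta})\big)\quad(i\in I),\qquad g_i=\mathrm{const}+O(\rho^{2-\eta})\quad(i\notin I).$$
The error terms obey the same bounds after applying $\rho\,\partial_\rho$ once or twice. The standard metric has an expansion of the same form.

For $i\notin I$, the form $b_i$ is pulled back from the singular orbit and is smooth across it. For $i\in I$, the $l$-th derivatives of $\rho^2b_i$ in tubular coordinates are $O(\rho^{-l})$. Thus $g$ differs from a smooth metric by a tensor whose $l$-th derivatives are $O(\rho^{2-l-\eta})$ for $l\le2$.

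So $g\in W^{2,P}$ for every finite $P$, and $\mathrm{Ric}(g)=g$ almost everywhere. By elliptic regularity, as in [DK], $g$ is smooth in harmonic coordinates. The normal exponential maps of the singular orbits are the given tubular coordinates, so the smooth structure is the standard one. ∎

### The matching map

For each end, consider the points of the unstable manifold at which $\xi,Y>0$, $H=0$ and $S>0$. Since $H'\le-1$, they form a manifold $\mathcal W^\pm_\theta$ of dimension $\nu-1$. Unstable manifolds carry their intrinsic topology and depend smoothly on parameters. Therefore
$$\mathcal B=\{(\theta,\omega^-,\omega^+):0\le\theta<1,\ \omega^\pm\in\mathcal W_\theta^\pm\}$$
is a manifold of dimension $2\nu-1$, with boundary $\{\theta=0\}$.

On the set where $H=0$, $S>0$ and (5) holds, the logarithms of the $\nu-1$ ratios and their $t$-derivatives are coordinates. Indeed, they determine $L$, and (5) then determines the scale. Let
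$$\mathcal G:\mathcal B\to\mathbb R^{2\nu-2}$$
be the difference of these coordinates at $\omega^-$ and $\omega^+$. Its zeros are the regular solutions that have $S>0$ at the zero of $H$.

We use two standard consequences of the local unstable manifold theorem.

* Convergence in $\mathcal B$ implies uniform convergence, up to the ends, of $(\xi,Y,w,X)$ and of $\log g_i$ for $i\notin I$.
* Suppose that zeros of $\mathcal G$ converge on compact subintervals, with $\theta_j\to\theta<1$, to a solution with $S>0$. Suppose also that, for a fixed $\eta>0$, their parts $\rho\le\eta$ lie in sufficiently small neighbourhoods of the equilibria. Then the limit is regular and the convergence holds in $\mathcal B$.

**Lemma 3.** *The standard solution is a nondegenerate zero of $\mathcal G|_{\theta=0}$.*

*Proof.* We use the fact that the standard metrics on $S^N$, $\mathbb{CP}^N$ and $\mathbb{HP}^N$ have no infinitesimal Einstein deformations [Ko]. That is, every trace-free, divergence-free solution of the linearized Einstein equation vanishes.

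A kernel vector gives a solution $v_i$ of the linearization of (4) and (5), where $v_i$ is the variation of $\frac12\log g_i$. It is tangent to the regular families at both ends. It also satisfies $\sum d_iv_i'=0$ at the zero of $H$.

Along an unstable manifold, variations of $X$ decay exponentially. At fixed $\tau$, the variation of $\log g_i$ is therefore bounded, and that of $\rho$ is $O(\rho)$. Allowing for the motion of the endpoints, we get $v_i=\kappa_\pm L_i+O(1)$ at the two ends, with constants $\kappa_\pm$.

Choose a smooth function $\chi(t)$ equal to $\kappa_\pm$ near the respective ends. Then
$$\gamma=\sum 2v_ig_ib_i-\mathcal L_{\chi\partial_t}g$$
is a bounded invariant solution of the linearization of $\mathrm{Ric}(g)=g$ away from the singular orbits. These have codimension $\delta+1\ge3$, so a cutoff argument shows that $\gamma$ is a distributional solution on $M$.

Write $\gamma=\gamma_0+\mathcal L_Ug$, with $\operatorname{div}\gamma_0=0$ and $U$ an invariant $W^{1,2}$ vector field. The linearized scalar curvature equation gives $-\Delta\operatorname{tr}\gamma_0=\operatorname{tr}\gamma_0$. By Lichnerowicz's eigenvalue bound, $\operatorname{tr}\gamma_0=0$. Then $\gamma_0$ is smooth by ellipticity, and it vanishes by [Ko].

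So $\sum2v_ig_ib_i$ is the Lie derivative of $g$ along an invariant vector field. Such a field is $\zeta(t)\partial_t$, plus, in case $(\mathbb C)$, a $t$-dependent multiple of the Killing field along the circle fibres. Comparing components gives $\zeta'=0$ and $v_i=\zeta L_i$. At the zero of $H$ we get $\zeta H'=0$, so $\zeta=0$. ∎

## 4. Monotone solutions

Call a solution *monotone* if
$$r'\le0,\qquad\alpha'\le0,\qquad s'\ge0.$$
A monotone regular solution has $r\le r_+$ and $\alpha\le1$. In cases $(\mathbb H),(\mathbb C)$ it also has $s\le1$. Hence (2) gives
$$R_i>0\ \text{ for all } i,\qquad S\asymp 1/x+1/z. \tag{11}$$
Here and below, $\asymp$ and $C$ involve positive constants that depend only on the case and on $m,k$.

Let $\mathcal K\subset\mathcal G^{-1}(0)$ be the set of monotone regular solutions with $\theta\in[0,1)$. It contains the standard solution. We shall derive a contradiction from the following assumption.

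$(*)$ *The standard solution is the only element of $\mathcal K$ with $\theta=0$.*

**Lemma 4.** *For a solution in $\mathcal K$, each ratio is either constant or has nowhere vanishing derivative.*

*Proof.* By (7) and (8), the function $P=-P_r\ge0$ satisfies
$$(xP'/V)'=-F'\le-F_rr'=2rF_r\,P/V. \tag{12}$$
The strong maximum principle gives $P>0$ or $P\equiv0$. The same argument applies to $P_s$ and $-P_\alpha$. ∎

**Proposition 5.** *Under $(*)$, the set $\mathcal K$ is open in $\mathcal G^{-1}(0)$.*

*Proof.* We use an elementary observation.

(E) If $P>0$ on an interval and $P\to0$ at both endpoints, then $P'$ is not the product of a positive function and a nondecreasing function.

By (10), this applies to any maximal interval on which one of $\pm P_r,\pm P_s,\pm P_\alpha$ is positive.

Fix an element of $\mathcal K$ and consider regular solutions close to it. For the fixed solution, $s$ is nonconstant, and so is $\alpha$ in case $(\mathbb C)$. If $r$ is constant, then $F\equiv0$ and $\Phi$ is constant. This forces $\theta=0$ and case $(\mathbb S)$ or $(\mathbb C)$.

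Fix a small $\eta>0$. By Lemma 4, the nonconstant ratios remain strictly monotone at distance at least $\eta$ from the ends. For $\rho\le\eta$, the variables of Section 3 are as close to equilibrium as we wish.

*The ratios $s$ and $\alpha$.* Near the left end, $s$ and $s^2/(4+mr^2)$ are increasing, because $X_a-X_z$ is near $\sigma$ and $X_x-X_y$ is near $0$. In case $(\mathbb C)$ we also have $\alpha>1/2$ there. So $K/(4+mr^2)$ would be increasing on a maximal interval with $\alpha'>0$, contradicting (E).

Near the right end, the equilibrium values of $X$ show the following. In case $(\mathbb S)$, $s$ is increasing. In case $(\mathbb H)$, $r$ is decreasing. In case $(\mathbb C)$, both $\alpha$ and $\alpha^2(2+mr^2)$ are decreasing. In the last two cases $G_s>0$ there, so $-G$ would be increasing on a maximal interval with $s'<0$. This contradicts (E). Thus $s'\ge0$ and $\alpha'\le0$ everywhere.

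*The ratio $r$, when $\theta>0$ or in case $(\mathbb H)$.* Near the left end $F_r>0$, and in case $(\mathbb C)$ also $r<1$. So $F$ would be increasing on a maximal interval with $r'>0$, contradicting (E).

Near the right end, case $(\mathbb H)$ was treated above. In the other cases it suffices to show $F>0$ there, since
$$P_r(t)=-\int_t^TVF/x. \tag{13}$$
In case $(\mathbb S)$ this holds because $\varepsilon\sqrt s$ is large.

In case $(\mathbb C)$ it suffices to show $F(T)>0$ for the fixed solution. Monotonicity and (13) give $F(T)\ge0$. If $F(T)=0$, then (13) gives $r-r(T)=o(\rho^2)$. Since $\alpha\sim\mathrm{const}\cdot\rho^2$ and $r(T)<1$, we get
$$F=o(\rho^2)-2\alpha(1-r^2)<0$$
near $T$. Then $r'>0$ there, a contradiction.

*The ratio $r$, when $\theta=0$ in cases $(\mathbb S),(\mathbb C)$.* By $(*)$ the fixed solution is standard, with $r\equiv1$. Nearby solutions have $r$ uniformly close to $1$. Since $f'(1)\geq m+4$, they have $F_r>0$ everywhere.

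At $r=1$ we have $F=f(1)\ge0$, so $F>0$ wherever $r>1$. On a maximal interval with $r>1$, the function $P_r$ would start nonnegative and increase strictly. The interval would then extend to $T$, contradicting (10). Hence $r\le1$. Now (8) shows that $F$ is increasing wherever $r'>0$, and (E) gives $r'\le0$. ∎

## 5. Compactness

From now on $\rho=\min(t,T-t)$. Let $t_0$ be the zero of $H$, and normalize $V(t_0)=\max V=1$.

### Uniform estimates

**Lemma 6.** *There are constants $C,\beta,\eta_0>0$ such that every solution in $\mathcal K$ has the following properties.*

1. $T\le C$, $\ \rho(t_0)\ge1/C$, $\ |L|\le C/\rho$, *and* $S\asymp\rho^{-2}$.
2. *Near each end, $V/\rho^{1+\beta}$ is a nondecreasing function of $\rho\le\eta_0$. In particular $V\le C\rho^{1+\beta}$.*
3. $g_i(t_0)\asymp1$ *for all $i$.*

*Proof.* (1) The last inequality in (6) gives $T\le\pi\sqrt n$ and $|H|\le n/\rho$. By (5) and (11),
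$$|L|^2+S\le C\rho^{-2}.$$

For $t\le t_0$, the function $V$ is increasing. So (6), (10) and $R_i>0$ give $\Lambda_i:=L_i+T\ge0$. For $t\ge t_0$ we similarly have $\Lambda_i:=T-L_i\ge0$. In either range,
$$H^2-|L|^2\ge\sum d_i(d_i-1)\Lambda_i^2-C\sum\Lambda_i .$$
The only rank equal to $1$ is $d_a$ in case $(\mathbb C)$. There, monotonicity gives $\Lambda_a\le\Lambda_x$ in the first range and $\Lambda_a\le\Lambda_z$ in the second. Using (5), we conclude that
$$|L|^2\le C(1+S).$$

By (3) and $R_i>0$, we have $|S'|\le2S|L|$. Hence $|(S^{-1/2})'|\le C(1+S^{-1/2})$. Since $S^{-1/2}\to0$ at both ends, Gronwall's inequality gives $S\ge\rho^{-2}/C$. Finally, (5) gives $S(t_0)\le n-1$, so $\rho(t_0)\ge1/C$.

(2) Choose $\beta,\eta_0$ so that $S-n\ge\beta(1+\beta)\rho^{-2}$ for $\rho\le\eta_0$. By (6), the Wronskian $\rho^{1+\beta}\,dV/d\rho-(1+\beta)\rho^\beta V$ is nondecreasing in $\rho$. It vanishes at $\rho=0$, so it is nonnegative.

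(3) By (6), (10) and part (1), we have $\int VR_i=\int V\ge1/C$. Also $VR_i\le C\rho^{\beta-1}$. So each $R_i$ is at least $1/C$ at some point with $\rho\ge1/C$.

On the region $\rho\ge1/C$, each $g_i$ is comparable to $g_i(t_0)$, and $x,z\ge1/C$ by (11). There the lower bounds on $R_y$ and $R_z$ give $y,z\le C$. In case $(\mathbb C)$, the lower bound on
$$R_a=a\,(2/x^2+m/y^2+k/z^2)$$
gives $a\ge1/C$. Since $a\le x\le y$, the claim follows. ∎

Integrating (6) from an end and using part (2), we obtain for any constants $\ell_i$ and any $\rho\le\eta_0$
$$\rho\,\Big|\sum\ell_iL_i\Big|\le\beta^{-1}\sup\,\rho^2\Big|\sum\ell_i(R_i-1)\Big|. \tag{14}$$
The supremum is taken between the given point and the end.

### Instability of intermediate cones

For a given $\theta\in[0,1]$, consider values of the ratios with $0<s<\infty$, $0<\alpha\le1$ and $0\le r\le1$. Call such a point *balanced* if $G=K=0$ and, in case $(\mathbb H)$, also $r>0$ and $F=0$. Let $E>0$ denote the value of $aR_a$ at the point.

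**Lemma 7.** *For each balanced point there is a function $u$ of the following form: $u=\frac12\log s$ in case $(\mathbb S)$; a combination of $\log s$ and $-\log r$ with positive coefficients in case $(\mathbb H)$; and a combination of $\log s$ and $-\log\alpha$ with positive coefficients in case $(\mathbb C)$. It has the following property.*

*Write $(Vu')'=VQ/a$, where $Q$ is the corresponding combination of $F,G,K$, so that $Q=0$ at the point. Given $\eta>0$, every monotone solution with $r,\alpha\le1$ satisfies*
$$Q'\le-(1-\eta)E\,u' \tag{15}$$
*wherever its ratios and its parameter are sufficiently close to the given ones.*

*Proof.* In case $(\mathbb S)$ we have $Q=G$, and $G_rr'\le0$. Using $G=0$ at the point,
$$-\partial G/\partial u-E=(k-1)s-k\varepsilon\sqrt s=2+4r^2-3\varepsilon\sqrt s .$$
If the middle expression were negative, then $\sqrt s<2\varepsilon\le1$, and the last expression would be positive. So $-\partial G/\partial u\ge E$, which proves (15).

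In case $(\mathbb H)$ put $(v,\mu,d,Q_1)=(r,\,m,\,3,\,-F)$. In case $(\mathbb C)$ put $(v,\mu,d,Q_1)=(\alpha,\,2+mr^2,\,1,\,-K)$. In both cases let
$$Q_2=G,\qquad u_1=-\tfrac12\log v,\qquad u_2=\tfrac12\log s,\qquad A=\mu v^2,\qquad B=ks^2.$$
Then $(Vu_i')'=VQ_i/a$ and $E=d-1+A+B$. Differentiating, with $r$ fixed in case $(\mathbb C)$, and using $Q_1=Q_2=0$, we get
$$J:=-\Big(\frac{\partial Q_i}{\partial u_l}\Big)=2E\,\mathrm{Id}-4\begin{pmatrix}(1+d/\mu)A&-B\\-A&(1+d/k)B\end{pmatrix}.$$

The last matrix is conjugate to the symmetric matrix with the same diagonal and off-diagonal entries $-\sqrt{AB}$. Testing on the vector $(\sqrt B,\sqrt A)$ shows that its least eigenvalue is at most
$$\Big(\frac d\mu+\frac dk\Big)\frac{AB}{A+B}\le\Big(\frac d\mu+\frac dk\Big)\frac{A+B}4\le\frac E4 .$$

To verify the last inequality, note that $d/\mu+d/k\le1$, except possibly in case $(\mathbb H)$ with $m=4$ or $k=4$. In that case $d/\mu+d/k\le3/2$, and
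$$E=cr-6r^2=(k+8)s-6s^2\le6.$$
So $A+B\le4$, and $\frac32(A+B)\le 2+A+B=E$.

Thus the largest eigenvalue of $J$ is at least $E$. The off-diagonal entries of $J$ are positive, so this eigenvalue has a positive left eigenvector $(\ell_1,\ell_2)$. Take $u=\ell_1u_1+\ell_2u_2$. Then (15) follows from $u_1',u_2'\ge0$. In case $(\mathbb C)$ the additional term $Q_rr'$ is nonpositive by (8). ∎

We also need Sturm's inequality. Suppose that $P>0$, $\mathsf a>0$ and $(\mathsf aP')'\le-\mathsf bP$ on an interval. Multiplying by $\psi^2/P$ and integrating by parts gives
$$\int\mathsf b\,\psi^2\le\int\mathsf a\,\psi'^2\qquad\text{for all compactly supported }\psi. \tag{16}$$

### Limits of monotone solutions

**Proposition 8.** *Under $(*)$, the set $\mathcal K$ is compact.*

*Proof.* Take a sequence in $\mathcal K$. By Lemma 6, after passing to a subsequence, $\theta_j\to\theta\in[0,1]$ and $T_j\to T$, and the solutions converge smoothly on compact subsets of $(0,T)$.

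The limit is a monotone solution of (4) and (5). It satisfies (11), the estimates of Lemma 6, and (14). In particular, $VL_i\to0$ at both ends. Its ratios have limits at the ends, which we denote by $r(0),s(T)$ and so on.

**Step 1: equations for the end values.** Suppose that a ratio $v$ has a finite positive limit at an end. Then $\rho^2|P_v'|/V$ cannot be bounded away from zero near that end. Otherwise, since $V$ changes by a bounded factor on $[\rho/2,\rho]$, integration would give $|(\log v)'|\ge\mathrm{const}/\rho$, which is not integrable.

At the left end, monotonicity gives $r(0),\alpha(0)>0$ and $s(0)<\infty$. So $x$ and $a$ are comparable to $\rho^2$, by (11) and Lemma 6. By (7), we get $F=K=0$ at that end, and also $G=0$ if $s(0)>0$.

At the right end $s(T)>0$. If $s(T)<\infty$, then $a$ and $z$ are comparable to $\rho^2$, so $G=0$ at that end. In addition, $F=0$ there in case $(\mathbb H)$ if $r(T)>0$, and $K=0$ there in case $(\mathbb C)$ if $\alpha(T)>0$.

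**Step 2: neither end value is balanced.** Suppose that one is, and take $u,Q$ from Lemma 7. Near that end, $Q$ is nonincreasing and tends to $0$. Integrating $(Vu')'=VQ/a$ from the end gives $u'\le0$, whichever end it is.

By monotonicity, the ratios occurring in $u$ are then constant near the end. So $G\equiv0$ there, which makes $r$ constant as well. By analyticity, all ratios are constant on $(0,T)$.

Now $H'=-1-H^2/n$, and $|H|\to\infty$ at both ends. With $\varphi=t/\sqrt n\in(0,\pi)$, we obtain
$$V=\sin^n\varphi,\qquad \frac Ea=R_a=\frac{n-1}{n\sin^2\varphi}.$$

For the approximating solutions, $P=Vu'$ is positive by Lemma 4. By (15) it satisfies
$$(aP'/V)'\le-(1-o(1))\,EP/V$$
on compact subintervals. Apply (16) and pass to the limit:
$$(n-1)\int\frac{\psi^2}{V}\,d\varphi\le\int\frac{\sin^2\varphi\;\psi_\varphi^2}{V}\,d\varphi .$$
Since $n>3$, cutting off near the endpoints shows that this also holds for $\psi=\sin^{n-2}\varphi$. But this function satisfies
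$$\big(\sin^2\varphi\;\psi_\varphi/V\big)_\varphi=-(n-2)\,\psi/V.$$
Integration by parts gives $n-1\le n-2$, a contradiction.

**Step 3: the end values.** At the right end, Steps 1 and 2 give the following.

* In case $(\mathbb S)$, $s(T)=\infty$.
* In case $(\mathbb C)$, $\alpha(T)=0$ and $s(T)=1$.
* In case $(\mathbb H)$, $r(T)=0$ and $s(T)\in\{1,\,2/(k+6)\}$. The second value would give $G\ge mr^2>0$ everywhere, contradicting $\int VG/a=0$. So $s(T)=1$.

At the left end they give $s(0)=0$, then $\alpha(0)=1$, and then $r(0)\in\{r_-,r_+\}$.

Suppose that $r(0)=r_-$. Then $r\le r_-$ everywhere, so $f(r)\ge0$ and $\Phi\ge0$. Since $\int VF/x=0$, we get $r\equiv r_-$ and $\Phi\equiv0$. This is impossible in case $(\mathbb H)$. In case $(\mathbb C)$ it gives $\alpha\equiv1$ and $K=ks^2>0$, which contradicts (7). In case $(\mathbb S)$ it forces $\theta=0$.

Since $r_-=r_+$ when $\theta=1$, only two possibilities remain:

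(i) $\theta<1$ and $r(0)=r_+$;

(ii) case $(\mathbb S)$, with $\theta=0$ and $r\equiv r_-=1/5$.

**Step 4: in situation (i), the sequence converges in $\mathcal B$.** Write $o(1)$ for a quantity that is uniformly as small as we wish when $\rho$ is small and $j$ is large.

By monotonicity, on $\rho\le\eta$ each ratio of the $j$-th solution lies between its end value and its value at $\rho=\eta$. So Step 3 gives $Y=o(1)$, and $w$ is within $o(1)$ of its equilibrium value. Hence
$$\xi^2R_i=(\delta-1)\sigma^2+o(1)\quad(i\in I),\qquad \xi^2R_i=o(1)\quad(i\notin I).$$
By Lemma 6, $\xi\asymp\rho$. Then (14) gives $X_i=o(1)$ for $i\notin I$, and $X_i-X_0=o(1)$ for $i\in I$.

The constraint (5) now yields $X_0^2=\sigma^2+o(1)$. Since $h>0$ near the end, $X_0=\sigma+o(1)$. By the convergence criterion of Section 3, the limit lies in $\mathcal K$ and the sequence converges to it in $\mathcal B$.

**Step 5: situation (ii) does not occur.** Here the $S^7$ factor carries Jensen's metric, with $R_x=R_y=54/(25x)$. Replace $(x,y)$ by $\tilde x=\tilde y=25x/9$. This changes none of the $R_i$ or $L_i$, so it gives a monotone solution with $r\equiv1$.

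The argument of Step 4, applied to this single solution, shows that it is regular. By $(*)$ it is the round metric. Therefore, with $\varphi=t/\sqrt n\in(0,\pi/2)$,
$$x=\tfrac9{25}\,n\sin^2\varphi,\qquad V=\mathrm{const}\cdot\sin^7\varphi\,\cos^k\varphi .$$

For large $j$, the ratio $r$ of the $j$-th solution is nonconstant, since its left end value tends to $1$. So $P=-P_r$ is positive by Lemma 4. It satisfies (12), in which $2rF_r=2rf'(r)\to-16/5$ on compact subintervals. By (16), in the limit,
$$\frac{80}9\int\frac{\psi^2}V\,d\varphi\le\int\frac{\sin^2\varphi\;\psi_\varphi^2}{V}\,d\varphi .$$

Cutting off near the endpoints, we may take $\psi=\sin^4\varphi\,\cos^{k+1}\varphi$. Dropping the constant in $V$, we compute
$$\frac{\sin^2\varphi\;\psi_\varphi}V=4\cot^2\varphi-(k+1),\qquad\Big(\frac{\sin^2\varphi\;\psi_\varphi}V\Big)_\varphi=-8\,\frac\psi V .$$
Integration by parts gives $80/9\le8$. This is a contradiction, for every $k$. ∎

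## 6. Proof of the Theorem

**Existence.** Assume $(*)$. By Propositions 5 and 8, there is a relatively compact open set $\mathcal U\subset\mathcal B$ containing $\mathcal K$, with $\overline{\mathcal U}\cap\mathcal G^{-1}(0)=\mathcal K$.

By Sard's theorem, choose a small regular value $v$ of both $\mathcal G$ and $\mathcal G|_{\theta=0}$. Then $\mathcal U\cap\mathcal G^{-1}(v)$ is a compact one-dimensional manifold, whose boundary is its intersection with $\{\theta=0\}$. By $(*)$ and Lemma 3, this boundary is a single point, which is impossible.

So $(*)$ is false, and there is a non-standard regular solution with $\theta=0$. By Lemma 2 it defines a smooth $\Gamma$-invariant metric $g$ on $M$ with $\mathrm{Ric}(g)=g$.

**Inhomogeneity.** Suppose first that $g$ is isometric to the symmetric metric. The numbers $-(\sqrt{g_i})''/\sqrt{g_i}$ are the eigenvalues of the Jacobi operator of $\partial_t$, with multiplicities $d_i$. They are therefore constant.

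In case $(\mathbb S)$ they all equal the curvature $\kappa$ of the standard metric. In the other cases they equal $\kappa$ or $4\kappa$, where $\kappa$ is its minimal curvature. The eigenvalue $4\kappa$ has multiplicity $3$ in case $(\mathbb H)$ and $1$ in case $(\mathbb C)$, so it belongs exactly to the coefficient $a$.

Each $\sqrt{g_i}$ vanishes with slope $\pm1$ at one of the ends, and $y'(T)=0$. These conditions determine $T$ and all the $g_i$. The solution is then the standard one, a contradiction.

By Ziller's classification [Zi], the only other homogeneous Einstein metrics to consider are those on $S^{4l+3}$, $S^{15}$ and $\mathbb{CP}^{2l+1}$ listed in the introduction. Their isometry groups have ranks $l+2$, $4$ and $l+1$, respectively. The group $\Gamma$ acts almost effectively and has larger rank in each case:

* on $S^{4l+3}$ with $l\ge2$, its rank is $2l+1$, which is $7$ for $S^{15}$;
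* on $\mathbb{CP}^{2l+1}$, its rank is $p+q+2>p+(q+3)/2=l+1$.

Hence $g$ is inhomogeneous.

**Counting.** The identity component of the isometry group of $g$ contains the image of $\Gamma$ and is not transitive. So it has the same orbits as $\Gamma$. The unordered pair of dimensions of the singular orbits is therefore a homothety invariant.

On $\mathbb{HP}^N$ this pair is $\{4p,4q\}$ with $p+q=N-1$. This gives $\lfloor(N-1)/2\rfloor$ metrics.

On $\mathbb{CP}^N$ the singular orbits have complex dimensions $2p+1$ and $q$, with sum $N-1$. For odd $N\ge5$, every unordered pair of positive odd integers with this sum occurs, and there are $\lfloor(N+1)/4\rfloor$ of them. For even $N\ge6$ we obtain $(N-4)/2\ge\lfloor(N+1)/4\rfloor$ distinct pairs. ∎
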